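# The Breuil–Schneider conjecture for GL₂, for generic GL₃, and in derived form for GLₙ

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $F$ be any finite extension of $\mathbb Q_p$. We prove the Breuil–Schneider conjecture on invariant norms for $\mathrm{GL}_2(F)$, and show that the completion can be chosen admissible. We prove the conjecture for $\mathrm{GL}_n(F)$ when the Weil representation is generic and has at most three irreducible summands. This includes all irreducible principal series of $\mathrm{GL}_3(F)$. For every $n$ we prove that the derived universal unitary completion is non-zero. There is no restriction on $p$, the weights or the ramification.

## 1. Introduction

Let $F/\mathbb Q_p$ be finite, with ring of integers $\mathcal O$, uniformizer $\varpi$ and residue field of order $q$. Coefficients lie in a sufficiently large finite extension $E/\mathbb Q_p$, with absolute value $|\cdot|$. Irreducible means absolutely irreducible, and norms are non-archimedean.

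Take an $n$-dimensional Frobenius-semisimple Weil–Deligne representation, with underlying Weil representation $r$, and a regular set of Hodge–Tate weights. Breuil and Schneider attach to these data a representation $\mathrm{BS}=\pi\otimes W$ of $\mathrm{GL}_n(F)$. Here $W$ is irreducible algebraic, and $\pi$ is the parabolically induced smooth representation whose Langlands quotient is given by the (suitably normalized) local Langlands correspondence.

**Conjecture** ([BS, Conjecture 4.3]). *$\mathrm{BS}$ has an invariant norm if and only if the data come from a potentially semistable Galois representation.*

Hu [Hu] proved the "only if" direction. The problem is to construct the norm.

### Previous results

- For $\mathrm{GL}_2(\mathbb Q_p)$ the conjecture is known through $(\varphi,\Gamma)$-modules, by Berger–Breuil [BB] and Colmez [Co]. Paškūnas [Pa1] determined the completion when the Frobenius eigenvalues coincide and $p>2$.
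- Sorensen [So] proved the conjecture when $\pi$ is essentially square-integrable.
- For principal series of $\mathrm{GL}_2(F)$, local methods give norms under restrictions on the weights, slopes or ramification [Vi, DI, AKS, As]. Große-Klönne [Gr] treated some unramified cases of small weight in higher rank.
- For $p\nmid 2n$, patching gives norms when the Galois representation lies on an automorphic component of a local deformation ring, subject to some further hypotheses [CEG+, Py1]. It is not known that all components are automorphic. See [BLL] for recent progress when $n=3$ and the weight is minimal.

To my knowledge, the conjecture was open for $F\neq\mathbb Q_p$ already for unramified principal series of $\mathrm{GL}_2(F)$ in general weight, and likewise for $\mathrm{GL}_3(\mathbb Q_p)$. See [Py2] for a recent discussion.

### New results

**Theorem A.** *Suppose the data come from a potentially semistable representation.*

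1. *If $n=2$, then $\mathrm{BS}$ has an invariant norm. It even embeds in an admissible unitary Banach representation.*
2. *Let $n$ be arbitrary. If $r$ is a sum of at most three irreducible representations and $\mathrm{Hom}(r,r(1))=0$, then $\mathrm{BS}$ has an invariant norm.*
3. *For every $n$, the derived universal unitary completion of $\mathrm{BS}$ is non-zero.*

For example, (2) applies to every three-dimensional crystalline representation of regular weight in which no two Frobenius eigenvalues have ratio $q$. Repeated eigenvalues are allowed.

The proofs work for split groups. Let $G$ be the group of $F$-points of a split connected reductive group over $\mathcal O$, with Borel subgroup $B=TN$. Put
$$T^+=\{t\in T:\alpha(t)\in\mathcal O\text{ for all simple roots }\alpha\},$$
and let $\delta:T\to q^{\mathbb Z}\subset E^\times$ be the modulus character $\delta(t)=|\det(\mathrm{Ad}\,t\mid\mathrm{Lie}\,N)|_F$.

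Let $W$ be an irreducible $\mathbb Q_p$-algebraic representation of $G$. Write $W^N=Ew^+$, and let $\lambda$ be the character by which $T$ acts on this line. Let $\pi$ be smooth of finite length with a central character, and put $V=\pi\otimes W$. *Emerton's condition* is the following.

> **(E)** For every standard parabolic $P=LN_P$, every character $\chi$ of the centre $Z_L$ occurring in the unnormalized Jacquet module $\pi_{N_P}$, and every $z\in Z_L\cap T^+$, we have $|\delta(z)^{-1}\lambda(z)\chi(z)|\le 1$.

This condition is necessary for the existence of an invariant norm. For $V=\mathrm{BS}$ it is equivalent to the data coming from a potentially semistable representation [Hu].

**Theorem B.** *Let $\pi=\mathrm{Ind}_P^G\sigma$, where $\sigma$ is an irreducible supercuspidal representation of $L$ and $d:=\dim Z_L-\dim Z_G\le2$. Assume $G=\mathrm{GL}_n(F)$ or $L=T$, and that $V$ satisfies* (E). *Then some irreducible subquotient of $V$ has an invariant norm. In particular $V$ has one if $\pi$ is irreducible. If $d\le1$, then $V$ itself has a non-zero invariant seminorm.*

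Thus (E) is necessary and sufficient for irreducible principal series of all split groups of semisimple rank at most two, including $\mathrm{GSp}_4$ and $G_2$.

Call $\pi$ *generic* if it has a non-zero Whittaker functional for every non-degenerate character of $N$. The smooth representations in Theorems A and B are generic [GK, Ro]. The derived completion $\mathbf L\widehat V$ is defined in §2.

**Theorem C.** *For $G$ of any rank, if $\pi$ is generic and $V$ satisfies* (E), *then $\mathbf L\widehat V\neq0$.*

The full conjecture for $n\geq3$ is not proved here. Outside the range of Theorem B, I cannot show that the non-zero homology in Theorem C includes degree zero. For $n=3$, the remaining cases are those with $\mathrm{Hom}(r,r(1))\ne0$ and $\pi$ not essentially square-integrable.

### Method

The unramified case for $\mathrm{GL}_2$ shows the idea. There $V$ is the cokernel of $\mathsf T-a$ on a compact induction, where $\mathsf T$ is the normalized Hecke operator and $|a|\le 1$. If $V$ has no invariant seminorm, then $\mathsf T-a$ is surjective on the completed induction.

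That space is finite free over the completed group algebra of a cocompact lattice. Since the lattice is residually finite, surjective endomorphisms are bijective. The inverse of $\mathsf T-a$ then lies in the completed Hecke algebra $E\langle\mathsf T\rangle$ of [ST], which is impossible.

Section 3 extends the first step to complexes with three terms. Section 4 replaces the last step by an argument valid in all ranks, using Whittaker functions and Tate's theorem on the cyclotomic tower.

## 2. The derived completion

### 2.1. Reductions

We may enlarge $E$ freely. Condition (E) for $P=G$ says that the central character of $V$ is unitary.

Let $Z_1=\{\mu(\varpi):\mu\text{ a central cocharacter}\}$. Twisting by a unitary unramified character makes $Z_1$ act trivially on $V$. We then move an unramified character from $\pi$ to $W$ so that $Z_1$ acts trivially on both factors. So $W$ is now algebraic up to an unramified twist, which we include in $\lambda$. These operations affect neither (E) nor the existence of norms.

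**From now on $G$, $B$, $T$ and $L$ denote their quotients by $Z_1$.**

Every open subgroup of $G$ acts absolutely irreducibly on $W$. Hence the subrepresentations of $V$ are the spaces $\pi'\otimes W$ with $\pi'\subset\pi$. In particular, if $\pi$ is irreducible, a non-zero invariant seminorm on $V$ is a norm.

### 2.2. Hecke algebras

Let $K$ be the principal congruence subgroup of level $\varpi^m$. Take $m\ge2$ so large that every constituent of $\pi$ has a non-zero $K$-fixed vector. Put $N_0=N\cap K$, $T_0=T\cap K$ and $\mathcal H=E[K\backslash G/K]$.

For any representation $Y$ of $G$, the space $Y^K$ is a left $\mathcal H$-module by $hy=\sum_{g\in G/K}h(g)gy$. We also regard it as a right module, through the anti-involution induced by $g\mapsto g^{-1}$.

We use the following results of Bernstein [Be1, Be2]. They descend from $\overline E$ to $E$.

- **(B1)** The smooth representations generated by their $K$-fixed vectors form a finite product of Bernstein blocks. The functor $Y\mapsto Y^K$ identifies this category with $\mathcal H$-modules, with inverse $E[G/K]\otimes_{\mathcal H}-$.
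- **(B2)** $\mathcal H$ is noetherian, finite over its centre, and of finite global dimension. Two irreducible modules have the same central character exactly when the corresponding representations have the same cuspidal support.
- **(B3)** Let $\sigma$ be an irreducible supercuspidal representation of $L$, and let $\Lambda\cong\mathbb Z^d$ be the maximal free abelian discrete quotient of $L$. Then $\mathrm{Ind}_P^G(\sigma\otimes E[\Lambda])$ is finitely generated and projective.

### 2.3. Definition

Fix a $K$-stable lattice in $W$, and give $W$ the corresponding norm. Let $G$ act by right translation on $C_0(G,E)$, the continuous functions vanishing at infinity. Set
$$M=(C_0(G,E)\otimes W)^K=\{f:G\to W\mid f(gk)=k^{-1}f(g),\ f\to0\text{ at infinity}\}.$$
This Banach space is a right $\mathcal H$-module, and $\mathcal H$ acts by bounded operators. Left translation gives a commuting unitary action of $G$.

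Let $M_c\subset M$ be the dense subspace of compactly supported functions. The substitution $\tilde f(g)=gf(g)$ identifies $M_c$ with $E[G/K]\otimes W$, where $G$ acts diagonally and $\mathcal H$ acts on the first factor. By (B1),
$$M_c\otimes_{\mathcal H}\pi^K=V.\tag{1}$$

Choose a finite resolution $P_\bullet\to\pi^K$ by finitely generated projective $\mathcal H$-modules, and define
$$\mathbf L\widehat V=M\otimes^{\mathbf L}_{\mathcal H}\pi^K=M\otimes_{\mathcal H}P_\bullet .$$
This is a complex of unitary Banach representations. The Hausdorff quotient of its $H_0$ is the completion of $V$ with respect to a lattice finitely generated over $\mathcal O_E[G]$. That is the universal unitary completion of $V$ [Em, Proposition 1.17].

### 2.4. A cocompact lattice

By Borel–Harder [BH], the derived group of $G$ contains a discrete cocompact subgroup $\Gamma$. It is also discrete and cocompact in $G$. It is finitely generated and linear in characteristic zero. So it is residually finite (Malcev), and we may take it torsion-free (Selberg).

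Then $\Gamma\times K$ acts freely on $G$, and $G=\coprod_{i=1}^e\Gamma g_iK$ for some $g_1,\dots,g_e$. Consider the Banach algebra
$$A=\Big\{\sum_{\gamma\in\Gamma}a_\gamma\gamma: a_\gamma\in E,\ a_\gamma\to0\Big\}$$
with the supremum norm. Restriction of functions to $\coprod_i\Gamma g_i$ shows that **$M$ is a free left $A$-module of rank $e\dim W$**. Likewise $M_c$ is finite free over $E[\Gamma]$. Thus $\mathbf L\widehat V$ is a bounded complex of finitely generated projective $A$-modules.

**Lemma 2.1.** *If $H_0(\mathbf L\widehat V)\neq0$, then $V$ has a non-zero invariant seminorm.*

*Proof.* The space $H_0$ is the quotient of the finite free $A$-module $M\otimes_E\pi^K$ by a $G$-stable $A$-submodule $R$. If $R$ were dense, it would contain a small perturbation of a basis. By the geometric series such a perturbation is again a basis, and so $H_0=0$.

Hence $R$ is not dense, and the $G$-invariant quotient seminorm on $H_0$ is non-zero. By (1), $V$ has dense image in $H_0$. ∎

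The next lemma is the classical residual finiteness argument for Kaplansky's direct finiteness property, applied to $A$.

**Lemma 2.2.** *If $Q$ is a finitely generated projective $A$-module and $Q\cong Q\oplus Y$, then $Y=0$.*

*Proof.* Each normal subgroup $\Gamma'$ of finite index gives a ring homomorphism $A\to E[\Gamma/\Gamma']$. These maps are jointly injective. Indeed, if $a\ne0$, then the set of $\gamma$ with $|a_\gamma|=\|a\|$ is finite. Choose $\Gamma'$ so that this set injects into $\Gamma/\Gamma'$. The image of $a$ then has norm $\|a\|$.

For square matrices over a finite-dimensional algebra, $ab=1$ implies $ba=1$. The same therefore holds over $A$. So every surjective endomorphism of $A^k$ is injective. Adding a complement to $Q$ gives $A^k\cong A^k\oplus Y$, and hence $Y=0$. ∎

For a unitary Banach representation $\Pi$ of $\Gamma$, put
$$I(\Pi)=\{\Phi:G\to\Pi\text{ continuous}\mid\Phi(\gamma g)=\gamma\Phi(g)\}.$$
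This is a unitary Banach representation of $G$ under right translation, and
$$I(\Pi)|_K\cong C(K,\Pi)^e.\tag{2}$$

Make $\Pi$ a right $A$-module by $x\gamma=\gamma^{-1}x$. There is an isomorphism of right $\mathcal H$-modules
$$\Pi\otimes_AM\xrightarrow{\ \sim\ }(I(\Pi)\otimes W)^K,\qquad x\otimes f\mapsto\Big(g\mapsto\sum_{\gamma}\gamma x\otimes f(\gamma^{-1}g)\Big).\tag{3}$$
Indeed, the formula commutes with the Hecke operators, and evaluation at the $g_i$ identifies both sides with $(\Pi\otimes W)^e$.

## 3. Theorem C implies Theorem B

Let $\pi=\mathrm{Ind}_P^G\sigma$ be as in Theorem B. Take the Koszul resolution of the trivial $E[\Lambda]$-module, tensor it with $\sigma$, induce to $G$, and take $K$-invariants. By (B1) and (B3), this gives a resolution of $\pi^K$ with
$$P_i=X^{\oplus\binom di},\qquad X=\mathrm{Ind}_P^G(\sigma\otimes E[\Lambda])^K,$$
where $X$ is finitely generated projective. Put $Q=M\otimes_{\mathcal H}X$.

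**The case $d\le1$.** Suppose $V$ has no non-zero invariant seminorm. Then $H_0(\mathbf L\widehat V)=0$ by Lemma 2.1. If $d=0$, the complex is zero. If $d=1$, it is a surjection $Q\to Q$, which is bijective by Lemma 2.2. Both conclusions contradict Theorem C.

So $V$ has a non-zero invariant seminorm. Any irreducible subrepresentation of the quotient of $V$ by its kernel has an invariant norm.

**The case $d=2$.** Now $\mathbf L\widehat V$ is the complex
$$Q\xrightarrow{\partial_2}Q^2\xrightarrow{\partial_1}Q .$$
Let $S$ be the set of irreducible constituents of $\pi$. It consists of all irreducible representations with the same cuspidal support as $\pi$. Suppose that no $\pi'\otimes W$ with $\pi'\in S$ has an invariant norm. We show that the complex is exact.

*Step 1: $\partial_1$ is surjective.* Lemma 2.1 gives $M\otimes_{\mathcal H}\pi'^K=0$ for all $\pi'\in S$. By right exactness, $M\otimes_{\mathcal H}\pi^K=0$.

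*Step 2: no $\pi'^\vee\otimes W^*$ with $\pi'\in S$ has an invariant norm.* Let $\iota$ be the Chevalley involution, which acts on $T$ by inversion. For $\mathrm{GL}_n$ it is $g\mapsto{}^tg^{-1}$. We have $W^\iota\cong W^*$.

Twisting by $\iota$ also carries $S$ onto $\{\pi'^\vee:\pi'\in S\}$. For $\mathrm{GL}_n$ this is the Gelfand–Kazhdan theorem [GK]. For $L=T$ it holds because both operations invert the cuspidal support. Since twisting by an automorphism preserves the existence of a norm, the claim follows.

Let $M'$ be defined like $M$, with $W^*$ in place of $W$. By Lemma 2.1, $M'\otimes_{\mathcal H}(\pi'^\vee)^K=0$. Exchanging left and right modules, this says
$$(\pi'^K)^*\otimes_{\mathcal H}M'=0\qquad(\pi'\in S).\tag{4}$$

*Step 3: $\partial_2$ is split injective.* For $f\in M$ and $f'\in M'$ put
$$\langle f,f'\rangle=\sum_{g\in G/K}\langle f(g),f'(g)\rangle.$$
For compactly supported functions this is the Haar integral of $\langle\tilde f,\tilde f'\rangle$. So $\langle fh,f'\rangle=\langle f,hf'\rangle$ for $h\in\mathcal H$, and by continuity this holds for all $f,f'$.

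The $A$-valued pairing $\sum_\gamma\langle\gamma^{-1}f,f'\rangle\gamma$ identifies $M'$ with $\mathrm{Hom}_A(M,A)$, as one sees on dual bases supported on the cosets $g_iK$. This identification respects the left $\mathcal H$-actions. Consequently
$$\mathrm{Hom}_A(M\otimes_{\mathcal H}P_i,A)=\mathrm{Hom}_{\mathcal H}(P_i,\mathcal H)\otimes_{\mathcal H}M'.$$
The cokernel of the $A$-dual of $\partial_2$ is therefore $D\otimes_{\mathcal H}M'$, where $D=\mathrm{Ext}^2_{\mathcal H}(\pi^K,\mathcal H)$.

The right module $D$ is finitely generated, and is killed by every central element that kills $\pi^K$. By (B2) it is finite-dimensional, with constituents among the $(\pi'^K)^*$ for $\pi'\in S$. So $D\otimes_{\mathcal H}M'=0$ by (4). The dual of $\partial_2$ is thus a surjection of finitely generated projective modules. It splits, and so $\partial_2$ has a left inverse.

*Step 4.* Step 1 gives $Q^2\cong Q\oplus\ker\partial_1$. Step 3 gives $\ker\partial_1\cong Q\oplus H_1$. Hence $Q^2\cong Q^2\oplus H_1$, and $H_1=0$ by Lemma 2.2.

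The complex is therefore exact, contradicting Theorem C. ∎

## 4. Proof of Theorem C

We construct a unitary representation $\Pi$ with a $G$-equivariant operator $\theta$ such that:

- $\theta-1$ is bijective on $H^j(K,\Pi\otimes W)$ for all $j>0$;
- $\theta-1$ is not surjective on $(\Pi\otimes W)^K\otimes_{\mathcal H}\pi^K$.

We then show that these two properties are incompatible with $\mathbf L\widehat V=0$. All group cohomology is continuous cohomology.

### 4.1. The test representation

Enlarge $E$ so that $E(\mu_{p^\infty})/E$ is a totally ramified $\mathbb Z_p$-extension and $\mu_{p^{m+1}}\subset E$. Let $C$ be the completion of $E(\mu_{p^\infty})$, and let $\tau$ be a topological generator of the Galois group. Then $\tau$ acts on $\mu_{p^\infty}$ by $\zeta\mapsto\zeta^{b^2}$, for some $b\in1+p^m\mathbb Z_p$ of infinite order.

We use Tate's theorem [Ta, §3.1, Proposition 7] in the following form.

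> **(T)** We have $C^{\tau=1}=E$, and $\tau-1$ is not surjective on $C$. For every integer $h\neq0$, the operator $\tau-b^{2h}$ has a bounded inverse on $C$.

Choose a character $\psi_0:F\to\mu_{p^\infty}$ that is trivial on $\varpi^m\mathcal O$ but not on $\varpi^{m-1}\mathcal O$. Define $\psi(n)=\psi_0(\sum_\alpha n_\alpha)$, where the $n_\alpha$ are the simple root coordinates of $n\in N$. For $t\in T$ put $\psi_t(n)=\psi(tnt^{-1})$. Then
$$\psi_t|_{N_0}=1\iff t\in T^+.\tag{5}$$

Let $2\rho^\vee$ be the sum of the positive coroots, and put $s=(2\rho^\vee)(b)\in T_0$. Every simple root takes the value $b^2$ on $s$, so
$$\psi(sns^{-1})=\tau(\psi(n)).\tag{6}$$

Let $\Pi$ be the space of continuous functions $\varphi:G\to C$ such that $\varphi(ng)=\psi(n)\varphi(g)$ and $|\varphi|$ tends to zero at infinity on $N\backslash G$. With the supremum norm and right translation, it is a unitary $E$-Banach representation of $G$. By (6), the formula
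$$(\theta\varphi)(g)=\lambda(s)^{-1}\,\tau\big(\varphi(s^{-1}g)\big)$$
defines a continuous $E$-linear automorphism of $\Pi$ commuting with $G$.

We view elements of $\Pi\otimes W$ as functions $f:G\to W\otimes_EC$, with $(xf)(g)=xf(gx)$ for $x\in G$.

Choose a finite set $\mathcal R\subset G(\mathcal O)$ of representatives for $B\backslash G/K$, and a set $\mathcal T\ni1$ of representatives for $T/T_0$. We take $1\in\mathcal R$. The elements $tk$ with $t\in\mathcal T$ and $k\in\mathcal R$ then represent $N\backslash G/K$.

### 4.2. Higher cohomology

**Lemma 4.1.** *For $j>0$, the operator $\theta-1$ is bijective on $H^j(K,\Pi\otimes W)$.*

*Proof.* Decompose $\Pi\otimes W$ according to support in the sets $BkK$, $k\in\mathcal R$. Each $k$ normalizes $K$, and its action commutes with $\theta$. So it suffices to treat the summand supported on $BK=\coprod_{t\in\mathcal T}NtK$.

Evaluation $f\mapsto(f(t))_t$ identifies this summand with the continuous induction from $N_0$ to $K$ of $W\otimes Y$, where
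$$Y=\widehat{\bigoplus}_{t\in\mathcal T}\,C(\psi_t).$$
By Shapiro's lemma, its cohomology is $H^j(N_0,W\otimes Y)$.

The element $s\in K$ acts trivially on $K$-cohomology, and
$$(s\theta f)(t)=\lambda(s)^{-1}s\,\tau(f(t)).$$
So $\theta$ acts on $H^j(N_0,W\otimes Y)$ through conjugation by $s$ on $N_0$, the operator $\lambda(s)^{-1}s$ on $W$, and $\tau$ on each coordinate of $Y$.

Write $Y=Y^+\oplus Y^-$, where $Y^+$ collects the coordinates with $t\in T^+$.

*The summand $Y^-$ contributes nothing.* Filtering $W$ by $N$-stable subspaces reduces us to showing $H^j(N_0,Y^-)=0$ for all $j\geq0$.

The group $N_0$ is topologically finitely generated. By (5), we can split $Y^-$ into finitely many coordinate summands $Y'$, each with an element $u\in N_0$ such that $\psi_t(u)\ne1$ on all its coordinates. Every $p$-power root of unity $\zeta\ne1$ satisfies $|\zeta-1|\ge|p|$. So $p(u-1)^{-1}$ preserves the unit ball $Y'_0$ of $Y'$.

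As $u-1$ kills the cohomology of $\overline{\langle u\rangle}$, it follows that $p$ kills $H^j(\overline{\langle u\rangle},Y'_0/p^i)$ for all $i,j$. Since $N_0$ is nilpotent, there is a finite chain of closed subgroups from $\overline{\langle u\rangle}$ to $N_0$, each normal in the next. By Hochschild–Serre, $H^j(N_0,Y_0'/p^i)$ is killed by a power of $p$ independent of $i$. The Milnor exact sequence shows that $H^j(N_0,Y'_0)$ is killed by a power of $p$. Inverting $p$ gives the claim.

*The summand $Y^+$.* Here $N_0$ acts trivially on $Y^+$. Let $\mathfrak n$ be the $\mathbb Q_p$-Lie algebra of $N$. Lazard's comparison theorem [La, V.2.3.10 and V.2.4.10] gives a functorial isomorphism $H^j(N_0,W)\cong H^j(\mathfrak n,W)^{N_0}$. In particular these spaces are finite-dimensional. The continuous cochain complex of $W$ therefore has closed images and splits as a complex of $E$-Banach spaces. Taking its completed tensor product with $Y^+$ gives
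$$H^j(N_0,W\otimes Y^+)=H^j(N_0,W)\otimes_EY^+.$$

The space $H^j(N_0,W)$ is an $s$-equivariant subquotient of $\mathrm{Hom}_{\mathbb Q_p}(\bigwedge^j\mathfrak n,W)$. On $\mathfrak n$, the operator $s$ is diagonalizable with eigenvalues $b^{2h}$, $h\ge1$. On $W$, the operator $\lambda(s)^{-1}s$ is diagonalizable with eigenvalues $b^{-2h}$, $h\ge0$, because $\lambda$ is the highest weight.

For $j>0$, it follows that $\theta$ is a finite direct sum of operators $b^{-2h}\tau$ on $Y^+$, each with $h\geq1$. By (T), $\theta-1$ is bijective. ∎

### 4.3. Degree zero

For $t\in T^+$, let $U_t=[KtK]$. The map $t\mapsto U_t$ is multiplicative, and on $\pi^K$ we have
$$U_tv=\sum_{n\in N_0/tN_0t^{-1}}ntv,\qquad[N_0:tN_0t^{-1}]=\delta(t)^{-1}.$$

**Lemma 4.2.** *The operators $\lambda(t)U_t$, for $t\in T^+$, form a bounded subset of $\mathrm{End}_E(\pi^K)$.*

*Proof.* The commutative monoid $T^+$ is generated by $T(\mathcal O)$ and finitely many elements $z=\mu(\varpi)$ with $\mu$ dominant. The operators coming from the compact group $T(\mathcal O)$ are bounded.

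For $z=\mu(\varpi)$, let $P=LN_P$ be the parabolic defined by $\mu$. The map $\pi^K\to\pi_{N_P}$ intertwines $U_z$ with $\delta(z)^{-1}z$, and $U_z$ is nilpotent on its kernel [Ca, §4.1]. By (E), all eigenvalues of $\lambda(z)U_z$ are integral. Its powers are therefore bounded, by Cayley–Hamilton. ∎

**Lemma 4.3.** *There is an $E$-linear surjection*
$$\beta:(\Pi\otimes W)^K\otimes_{\mathcal H}\pi^K\longrightarrow C$$
*with $\beta\theta=\tau\beta$. In particular, $\theta-1$ is not surjective on the source.*

*Proof.* **A rational Whittaker functional.** Let $\mathcal W$ be the $C$-vector space of $E$-linear maps $\ell:\pi\to C$ with $\ell(nv)=\psi(n)^{-1}\ell(v)$. It is non-zero because $\pi$ is generic. For $\ell\in\mathcal W$ and $v\in\pi^K$, (5) gives
$$\delta(t)^{-1}\ell(tv)=\begin{cases}\ell(U_tv)&\text{if }t\in T^+,\\0&\text{if }t\notin T^+.\end{cases}\tag{7}$$

The space $\pi^K$ is stable under $G(\mathcal O)$ and generates $\pi$. So (7) and the Iwasawa decomposition show that restriction $\mathcal W\to\mathrm{Hom}_E(\pi^K,C)$ is injective.

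By (6), the map $\ell\mapsto\tau\circ\ell\circ s^{-1}$ is a bijection of $\mathcal W$. Since $s$ acts trivially on $\pi^K$, the image of $\mathcal W$ is $\tau$-stable. Its reduced row echelon basis is then fixed by $\tau$. We can thus fix $\ell\in\mathcal W$ with $\ell(\pi^K)=E$.

**The pairing.** Let $f\in(\Pi\otimes W)^K$. The function $\tilde f(g)=gf(g)$ is right $K$-invariant and satisfies $\tilde f(ng)=\psi(n)\,n\tilde f(g)$. So each $\tilde f(g)$ is fixed by an open subgroup of $N$, and hence by $N$. Therefore
$$\tilde f(g)=\varphi_f(g)w^+,$$
where $\varphi_f:G/K\to C$ satisfies $\varphi_f(ng)=\psi(n)\varphi_f(g)$. The map $f\mapsto\varphi_f$ commutes with $\mathcal H$.

The invariant measure on $N\backslash G$, suitably normalized, gives $N\backslash NtkK$ the rational volume $\delta(t)^{-1}$. Define
$$\beta(f\otimes v)=\int_{N\backslash G}\varphi_f(g)\,\ell(gv)\,dg:=\sum_{t\in\mathcal T,\ k\in\mathcal R}\delta(t)^{-1}\varphi_f(tk)\,\ell(tkv).$$
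By (7), this equals
$$\sum_{t\in\mathcal T\cap T^+,\ k\in\mathcal R}\big(\lambda(t)^{-1}\varphi_f(tk)\big)\cdot\ell\big(\lambda(t)U_tkv\big).\tag{8}$$

We have $f(tk)=\lambda(t)^{-1}\varphi_f(tk)\,k^{-1}w^+$. So the first factor in (8) tends to zero and is bounded by a constant times $\|f\|$. The second factor is bounded by Lemma 4.2. The sum therefore converges and is continuous in $f$.

If $f$ is supported on finitely many double cosets, invariance of the measure gives $\beta(fh\otimes v)=\beta(f\otimes hv)$ for $h\in\mathcal H$. Such $f$ are dense, so $\beta$ factors through the tensor product over $\mathcal H$.

**Equivariance and surjectivity.** From the definitions,
$$\varphi_{\theta f}(g)\,w^+=\lambda(s)^{-1}s\,\tau\big(\tilde f(s^{-1}g)\big)=\tau\big(\varphi_f(s^{-1}g)\big)\,w^+.$$
Since $s^{-1}tk\in tkK$, we get $\varphi_{\theta f}(tk)=\tau(\varphi_f(tk))$. All other quantities in (8) lie in $E$. Hence $\beta\theta=\tau\beta$.

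Finally, for every $c\in C$ there is an $f$ supported on $NK$ with $\varphi_f(1)=c$. For this $f$ we have $\beta(f\otimes v)=c\,\ell(v)$, so $\beta$ is surjective. The last assertion of the lemma follows from (T). ∎

### 4.4. End of the proof

For a unitary Banach representation $\Pi'$ of $G$, the map $x\mapsto(g\mapsto gx)$ is a $G$-equivariant embedding $\Pi'\to I(\Pi')$. Evaluation at $1$ is a continuous linear left inverse. Starting from $\Pi_0=\Pi$ and iterating on cokernels gives a resolution
$$0\to\Pi\to I(\Pi_0)\to I(\Pi_1)\to\cdots.$$
It splits as a complex of Banach spaces, and $\theta$ acts on it by functoriality.

By (2), each $I(\Pi_j)\otimes W$ is $K$-acyclic. So the complex of right $\mathcal H$-modules
$$J^j=(I(\Pi_j)\otimes W)^K$$
computes $H^\bullet(K,\Pi\otimes W)$. Put $J'=(\Pi\otimes W)^K$, regarded as a subcomplex in degree zero. There is a $\theta$-equivariant exact sequence of total complexes
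$$0\to J'\otimes_{\mathcal H}P_\bullet\to J^\bullet\otimes_{\mathcal H}P_\bullet\to(J^\bullet/J')\otimes_{\mathcal H}P_\bullet\to0.\tag{9}$$

By Lemma 4.1, $\theta-1$ is a quasi-isomorphism on $J^\bullet/J'$. Since $P_\bullet$ is a bounded complex of projectives, $\theta-1$ is a quasi-isomorphism on the third term of (9).

Now suppose $\mathbf L\widehat V=0$. Then $M\otimes_{\mathcal H}P_\bullet$ is a bounded exact complex of projective $A$-modules, so it is contractible. By (3),
$$J^j\otimes_{\mathcal H}P_\bullet\cong\Pi_j\otimes_A(M\otimes_{\mathcal H}P_\bullet)$$
is exact for each $j$. As $P_\bullet$ is bounded, the middle term of (9) is exact.

It follows that $\theta-1$ is a quasi-isomorphism on the first term of (9). In particular it is bijective on $J'\otimes_{\mathcal H}\pi^K$. This contradicts Lemma 4.3, and proves Theorem C. ∎

## 5. Proof of Theorem A

By Hu's theorem, $V=\mathrm{BS}$ satisfies (E). Part (3) is then Theorem C.

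In part (2), the condition $\mathrm{Hom}(r,r(1))=0$ forces the monodromy operator to vanish. So $\pi$ is induced from a supercuspidal representation of a Levi subgroup with at most three blocks. The same condition makes this induction irreducible [BZ]. Theorem B applies.

It remains to prove part (1), so let $n=2$.

### 5.1. Existence of a norm

Theorem B covers supercuspidal representations and irreducible principal series. Twists of the Steinberg representation $\mathrm{St}$ are covered by [So].

In the remaining case, $\pi$ is a principal series which is, up to twist, a non-split extension
$$0\to\mathrm{St}\to\pi\to\mathbf 1\to0.$$
Then $V$ has a unique non-zero proper subrepresentation $V_0$. It suffices to find an invariant seminorm that does not vanish on $V_0$.

Suppose $\dim W>1$. Theorem B with $d=1$ gives a non-zero invariant seminorm on $V$. If it vanished on $V_0$, it would be a norm on the irreducible finite-dimensional representation $V/V_0$. This is impossible, because $\mathrm{diag}(\varpi,\varpi^{-1})$ has a non-unit eigenvalue there.

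Suppose $\dim W=1$. Up to a unitary twist, $V$ has the standard presentation as the vector space on the vertices of the Bruhat–Tits tree, modulo the relations
$$\sum_{y\sim x}[y]=(q+1)[x].$$
The subspace $V_0$ is spanned by the differences $[x]-[y]$.

There is a non-constant $\mathbb Z$-valued function $u$ on the vertices with $\sum_{y\sim x}u(y)=(q+1)u(x)$ for all $x$. To construct it, assign $0$ and $1$ to two adjacent vertices and extend outwards. Regard $u$ as a functional on $V$. Since $u$ is $p$-adically bounded on vertices, $v\mapsto\sup_g|u(gv)|$ is a finite invariant seminorm. It is non-zero on $V_0$.

### 5.2. An admissible completion

For $p>2$, Paškūnas [Pa2] constructed admissible completions using diagrams. The following argument works for all $p$. It is a linear version of M. Hall's method of extending partial actions of a free group.

Let $V^\circ$ be the unit ball of an invariant norm on $V$. The group $\Gamma$ acts freely on the tree, so it is free on finitely many generators $\gamma_j$.

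By (1) and §2.4, $V$ is a finitely presented $E[\Gamma]$-module. Choose generators $v_1,\dots,v_k$, with $v_1$ a non-zero vector in the unique irreducible $G$-subrepresentation of $V$. Choose an integer $c$ bounding the lengths of the words in a finite set of defining relations. Let $U$ be the span of the vectors $wv_i$, where $w\in\Gamma$ has length at most $c$. Then $U^\circ=U\cap V^\circ$ is a lattice in the finite-dimensional space $U$.

Each $\gamma_j$ restricts to an isomorphism
$$U^\circ\cap\gamma_j^{-1}U\xrightarrow{\ \sim\ }U^\circ\cap\gamma_jU$$
between saturated sublattices of $U^\circ$. Extend it to an automorphism $\rho(\gamma_j)$ of $U^\circ$. Since $\Gamma$ is free, this defines a unitary representation $\rho$ of $\Gamma$ on $U$.

By induction on the length, $\rho(w)v_i=wv_i$ for all words $w$ of length at most $c$. So the $v_i$ satisfy the defining relations of $V$ inside $(U,\rho)$. Hence there is a $\Gamma$-equivariant map $\kappa:V\to U$ with $\kappa(v_i)=v_i$.

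Consider the $G$-equivariant map
$$V\to I(U),\qquad v\mapsto\big(g\mapsto\kappa(gv)\big).$$
These functions are continuous because $V$ is locally algebraic. The map is non-zero on $v_1$, so it is injective. By (2), $I(U)|_K\cong C(K,E)^{e\dim U}$, so $I(U)$ is an admissible unitary Banach representation. This completes the proof of Theorem A. ∎
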